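\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{re}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\I}{\mathcal I}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Spiral global solutions]{Spiral global solutions to the concave obstacle problem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Global solutions of the fully nonlinear obstacle problem are convex if the operator is convex, and also if it is concave and the dimension is two. We show that the restriction on the dimension is sharp. We construct a smooth, concave, uniformly elliptic operator in $\R^3$ with a nonconvex global solution whose rescalings are its own rotations. The coincidence set winds around two logarithmic spirals and has positive density at the origin. The blow-ups there form a circle, and none of them is homogeneous.

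Consequently, for concave operators in every dimension $n\ge3$, Caffarelli's dichotomy fails, blow-ups need not be unique, and there is no monotonicity formula of Weiss type.
\end{abstract}
\maketitle

\section{Introduction}

We study global solutions of the obstacle problem, that is, continuous viscosity solutions of
\begin{equation}\label{OP}
u\ge0\quad\text{and}\quad F(D^2u)\le1\quad\text{in }\R^n,\qquad F(D^2u)=1\quad\text{in }\{u>0\}.
\end{equation}
Our operators $F:\mathcal S_{n\times n}\to\R$ will have the following properties:

(H1) $F$ is uniformly elliptic and $F(0)=0$;

(H2) $F$ is concave;

(H3) $F\in C^\infty$, and its derivatives of every positive order are bounded.

\noindent We write $\Omega^c(u)=\{u=0\}$ for the coincidence set, $\Gamma(u)=\partial\{u>0\}$ for the free boundary, and $u_r(x)=r^{-2}u(rx)$.

For the Laplacian, the theory of the free boundary starts from the convexity of global solutions. This leads to Caffarelli's dichotomy \cite{Ca}: a blow-up is either a half-space solution or a quadratic polynomial. Convexity is also the first step in the classification of global solutions, which was completed by Eberle--Figalli--Weiss \cite{EFW}.

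For convex operators, the convexity of global solutions and the regularity of the free boundary are due to Lee \cite{Lee} and Lee--Shahgholian \cite{LS}; see also Figalli--Shahgholian \cite{FS}. Eberle--Yu \cite{EY} classified the global solutions with compact coincidence sets for $n\ge3$. Recently, Cao--Li \cite{CL} described the possible coincidence sets of all global solutions, and Beretti--Do--Jentzen--Kuckuck \cite{BDJK} extended this description to convex $C^1$ operators.

Much less is known for concave operators, although the Evans--Krylov theorem and the $C^{1,1}$ estimate remain available. Pure second derivatives are now subsolutions of the linearized equation, so the maximum principle does not bound them from below. Global solutions are still convex if $n=2$ (see \cite{LS} and \cite[Proposition 2.2]{CL}). For $n\ge3$, the structure theorem \cite[Theorem 1.5]{CL} takes the convexity of $u$ as a hypothesis. As far as we know, it has been open whether this hypothesis is needed, and whether Caffarelli's dichotomy holds.

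We show that convexity and the dichotomy both fail, already in $\R^3$.

\begin{thm}\label{thm:1}
Let $R_\alpha$ be the rotation through the angle $\alpha$ about a fixed axis of $\R^3$. There exist an operator $F$ satisfying (H1)--(H3), a number $\delta>0$, and an even solution $u$ of \eqref{OP} in $\R^3$, with $D^2u\in L^\infty(\R^3)$ and $0\in\Gamma(u)$, such that
\begin{equation}\label{spiral}
u_r(x)=u(R_{\delta\log r}\,x)\qquad\text{for all }r>0,\ x\in\R^3 .
\end{equation}
Moreover:

(i) The blow-ups of $u$ at the origin, and also its blow-downs, are exactly the functions $u\circ R_\alpha$, $0\le\alpha<2\pi$. They are pairwise distinct, and none of them is convex or homogeneous.

(ii) $\Omega^c(u)$ has nonempty interior but contains no segment issuing from the origin. The ratio $|\Omega^c(u)\cap B_r|/|B_r|$ is a positive constant, which can be made arbitrarily small by the choice of $F$ and $u$.

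(iii) The same function solves \eqref{OP} for a Bellman operator $M\mapsto\min_{A\in\mathcal M}\tr(AM)$, where $\mathcal M$ is a compact set of positive definite matrices.
\end{thm}

\begin{thm}\label{thm:2}
For every $n\ge3$ there is an operator satisfying (H1)--(H3) for which all of the following statements about solutions of \eqref{OP} with $0\in\Gamma(u)$ are false.

(a) $u$ is convex.

(b) Some blow-up at $0$ is a half-space solution or a quadratic polynomial.

(c) The blow-up at $0$ is unique.

(d) If $\inf_{r>0}|\Omega^c(u)\cap B_r|/|B_r|>0$, then $\Omega^c(u)$ is the subgraph of a Lipschitz function near $0$.

(e) There is a real functional $W$ on these solutions such that $r\mapsto W(u_r)$ is nondecreasing, and is constant only if $u$ is homogeneous.
\end{thm}

\begin{re}
By the planar result recalled above, the dimension in Theorem \ref{thm:1} cannot be lowered. The ellipticity ratio of our operator is large, and we do not estimate it. The operator is invariant under $R_\alpha$, but we make no claim about operators that are invariant under all rotations.
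\end{re}

Let us describe the construction. At each scale, $u$ is close to a quadratic form that is slightly negative near one line $\R e$, where the obstacle acts as a source. The source makes the form change with $\log r$ at a rate proportional to a matrix $Q$, which we call the drift. For this motion to be a rotation we need $e^TQe=0$. For a linear operator and a source on $\R e$, one always has $e^TQe<0$. However, a concave operator can spread the effect of the source over a wide planar sector containing $e$. We find a potential of such a sector whose drift has a null direction inside the sector, and we place the obstacle there. Barriers and a fixed point argument then give an exact solution.

Following the quadratic part of a solution across scales is an idea used in \cite{ASW,ALS}. Fitting the operator to a prescribed function is familiar from Nadirashvili--Vl\u{a}du\c{t} \cite{NV}, and \eqref{defw} below is a superposition of complex plane waves in the manner of Whittaker \cite{Wh}. Spiral interfaces in two-phase problems were constructed, by different methods, in \cite{AK,BET}. Statement (e) is modelled on the formula of Weiss \cite{We}.

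\medskip
\textbf{Notations}

(1) In Sections 3--6, $x=(x',x_3)\in\R^3$ and $\Sp=\partial B_1$. Primes on $\nabla$ and $D^2$ indicate derivatives in $x'$.

(2) $A:M=\tr(AM)$ and $M[x]=\frac12x^TMx$. The upper left $2\times2$ block of $Q$ is $Q'$. A $2\times2$ matrix is extended by zeros when it is used as a $3\times3$ matrix.

(3) $\Sigma=\{x_3=0,\ |x_1|\le|x_2|\}$ and $\Sigma^\circ=\{x_3=0,\ |x_1|<|x_2|\}$.

\medskip
Section 2 recalls the results that we use. We construct the potential in Section 3, the operator in Section 4 and the barriers in Section 5. Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections 6 and 7.

\section{Preliminaries}

For (1) below see \cite{Lee,FS}, for (2) see \cite{CCKS}, and for (3), a consequence of (2) and the Evans--Krylov estimate, see \cite[Chapter 6]{CC}.

\begin{pro}\label{pro:1}
Let $F$ satisfy (H1) and (H2).

(1) A solution of the obstacle problem in an open set is locally $C^{1,1}$ and nondegenerate. Hence its free boundary is locally porous and has measure zero.

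(2) If $u\in W^{2,\infty}_{loc}$ satisfies $F(D^2u)\le1$ (or $\ge1$) almost everywhere, then it does so in the viscosity sense.

(3) If $D^2u\in L^\infty(\R^n)$ and $F(D^2u)=1$ almost everywhere, then $u$ is a quadratic polynomial.
\end{pro}

We also need Savin's theorem on small solutions \cite[Theorem 1.1]{Sa}. It is important for us that its constants depend only on the behavior of the operator near zero.

\begin{pro}\label{pro:2}
Let $\Phi(N,z,x)$ be continuous on $\mathcal S_{n\times n}\times\R\times B_1$ and nondecreasing in $N$, with $\Phi(0,0,x)=0$. Suppose that on $\{|N|,|z|\le\rho\}$ it is uniformly elliptic with constants $\lambda,\Lambda$ and has $C^2$ norm at most $K$. Then there are $c,\beta>0$, depending only on $n,\lambda,\Lambda,\rho,K$, such that every viscosity solution of $\Phi(D^2v,v,x)=0$ with $|v|\le c$ satisfies $\|v\|_{C^{2,\beta}(B_{1/2})}\le\rho$.
\end{pro}

\begin{defn}
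A function $v$ on $\R^3\setminus\{0\}$ has drift $Q\in\mathcal S_{3\times3}$ if
\[
v(rx)=r^2\big(v(x)+Q[x]\log r\big)\qquad\text{for all }r>0 .
\]
\end{defn}

In this case $D^2v(rx)=D^2v(x)+Q\log r$. Thus $A:D^2v$ is homogeneous of degree zero whenever $A:Q=0$.

\begin{lemma}\label{le:z}
Let $L$ be a positive definite $3\times 3$ matrix. There is a linear map $f\mapsto z_f$, defined for even $f\in C^{2,1/2}(\Sp)$, such that $z_f$ is even, $L:D^2z_f=f(x/|x|)$, and $z_f$ has a drift $Y_f$ with $L:Y_f=0$. For $0<\beta\le1/2$,
\[
\|z_f\|_{C^{4,\beta}(\Sp)}+|Y_f|\le C(L,\beta)\|f\|_{C^{2,\beta}(\Sp)} .
\]
\end{lemma}

\begin{proof}
A linear change of variables reduces to $L=I$. Write $f=f_1+Y|_{\Sp}$, where $Y$ is a harmonic quadratic form and $f_1$ is orthogonal to all such forms. Take
\[
z_f=|x|^2\big((\Delta_{\Sp}+6)^{-1}f_1\big)(x/|x|)+\tfrac15Y(x)\log|x|
\]
and apply the Schauder estimates.
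\end{proof}

\section{A potential whose drift has a null direction inside the source}

For $h\in W^{1,3}(-1,1)$, define
\[
\I[h]=-\int_{-1}^1\frac{s\,h'(s)}{\sqrt{1-s^2}}\,ds .
\]
This bounded functional vanishes on affine functions and on odd functions. Integration by parts gives
\begin{equation}\label{Ipos}
\I[h]=\int_{-1}^1h\,(1-s^2)^{-3/2}ds\qquad\text{if }h(\pm1)=0,
\end{equation}
and $\I[h]=-\int h''\sqrt{1-s^2}\,ds$ for smooth $h$. For $Z\in\mathbb C\setminus[-1,1]$ we have $\int\sqrt{1-s^2}\,(Z-s)^{-1}ds=\pi(Z-\sqrt{Z^2-1})$. It follows that
\begin{equation}\label{Iform}
\I\Big[\frac1{Z-s}\Big]=\frac{-\pi}{(Z^2-1)^{3/2}},\qquad
\I\big[(1\pm s)\log|Z-s|\big]=\pi\Re\sqrt{\frac{Z\pm1}{Z\mp1}}-\pi .
\end{equation}
The last square root has positive real part, which tends to zero as $Z$ approaches a point of $(-1,1)$.

Given $k>0$, put
\[
L=\operatorname{diag}(k^2,1,1),\quad \gamma(s)=\sqrt{k^2+s^2},\quad \xi(s)=(1,-s),\quad \zeta=\xi(s)\cdot x'+i\gamma(s)|x_3| .
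\]
We call $\phi\in C^\infty[-1,1]$ \emph{admissible} if $\phi>0$ and
\begin{equation}\label{adm}
\I[\phi\gamma]=\I[s\phi\gamma]=0 .
\end{equation}
For such $\phi$, taking $\arg\zeta\in[0,\pi]$, we define
\begin{equation}\label{defw}
w(x)=\tfrac12\Re\I\big[\phi\,\zeta^2(\log\zeta-\tfrac32)\big].
\end{equation}

\begin{lemma}\label{le:w}
The function $w$ is even and has the following properties in $\R^3\setminus\{0\}$.

(1) It has a block diagonal drift $Q$, with $Q'=\I[\phi\,\xi\otimes\xi]$, $Q_{33}>0$ and $L:Q=0$.

(2) It is $C^1$ up to $\{x_3=0\}$, and $C^\infty$ up to $\Sigma^\circ$, from each side. Moreover, $L:D^2w=0$ outside $\Sigma$, and $\partial_3w(x',0^+)=-\partial_3w(x',0^-)\le0$.

(3) In a neighborhood of $\Sigma\setminus\{0\}$ there is a continuous matrix field $K$ such that $D'^2w\ge K$ outside $\Sigma$ and $D'^2w=K$ on $\Sigma^\circ$. The difference $D'^2w-K$ is unbounded near the edges of $\Sigma$.
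\end{lemma}

\begin{proof}
Replacing $x$ by $-x$ turns $\zeta$ into $-\bar\zeta$. This changes $w$ by a multiple of $\I[\phi\operatorname{Im}\zeta^2]$, which vanishes by \eqref{adm}. The drift is read off from \eqref{defw}. By \eqref{adm} and \eqref{Ipos},
\[
Q_{33}=-\I[\phi\gamma^2]=\I[\phi\gamma\,(\gamma(1)-\gamma)]>0 .
\]
The identity $k^2+s^2-\gamma^2=0$ gives $L:Q=0$, and $L:D^2w=0$ for $x_3\ne0$.

The function $\zeta\log\zeta\in W^{1,3}(-1,1)$ depends continuously on $x\neq0$. Hence $w$ is $C^1$ up to the plane, and
\[
\partial_3w(x',0^+)=\pi\I[\phi\gamma\,(sx_2-x_1)_+].
\]
By \eqref{adm}, we may subtract from $(sx_2-x_1)_+$ its affine interpolant at $s=\pm1$. Then \eqref{Ipos} shows that the result is negative on $\Sigma^\circ$ and zero elsewhere. Since $w$ is even in $x_3$, it solves the equation outside $\Sigma$. Near a point of $\Sigma^\circ$, split $\phi$ by a cutoff around $s=x_1/x_2$. On one piece $\zeta\ne0$. On the other $\partial_s\zeta\ne0$, and we may integrate by parts any number of times. This proves (2).

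Finally, $D'^2w=\I[\phi\,\xi\otimes\xi\log|\zeta|]$ and $|\zeta|^2=(x_2^2+x_3^2)|Z-s|^2$, where
\[
Z=\frac{x_1x_2+i|x_3|\sqrt{x_1^2+k^2(x_2^2+x_3^2)}}{x_2^2+x_3^2}.
\]
Write $\phi\,\xi\otimes\xi=(1+s)N_++(1-s)N_-+(1-s^2)N(s)$. Here $N$ is smooth, and $N_\pm$ are nonzero nonnegative constant matrices. By \eqref{Ipos}, the last term contributes the logarithmic potential of $N/\sqrt{1-s^2}$, which is continuous in $Z\in\mathbb C$. Thus \eqref{Iform} gives
\[
D'^2w=K+\pi\sum_\pm N_\pm\Re\sqrt{\frac{Z\pm1}{Z\mp1}}
\]
with $K$ continuous, and (3) follows.
\end{proof}

We set $H(t)=K(t,1,0)$ for $|t|\le1$, and denote derivatives in $t$ by dots.

\begin{defn}
The pair $(H,Q')$ is stable if $H\in C^2[-1,1]$ and the following holds for every $\tau\in[-1,1]$. The linear system
\[
\tr A=2,\qquad A:Q'=0,\qquad A:\dot H(\tau)=0
\]
has a unique solution $A_\tau\in\mathcal S_{2\times2}$, this solution is positive definite, $A_\tau:\ddot H(\tau)>0$, and
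\[
A_\tau:H(t)>c_\tau:=A_\tau:H(\tau)\qquad\text{for }t\in[-1,1]\setminus\{\tau\}.
\]
\end{defn}

By compactness, stability is an open condition in $C^2[-1,1]\times\mathcal S_{2\times2}$, and $A_\tau,c_\tau$ depend continuously on $\tau$ and on the pair.

\begin{lemma}\label{le:phi}
One can choose $k$ and an admissible $\phi$ such that:

(1) $(H,Q')$ is stable;

(2) $Q[(t,1,0)]=\frac12(t-t_-)(t-t_+)$ with $t_-<-1<t_+<1$;

(3) some quadratic form $\Theta_0(x')$ is positive on $\Sigma\setminus\{0\}$ and satisfies $A_\tau:D^2\Theta_0\le-3$ for all $\tau$.
\end{lemma}

\begin{proof}
\textit{Step 1. An explicit density.} Let
\[
\phi_0=\frac1{2\pi}+\phi_*,\qquad \phi_*(s)=\frac{3\sqrt3}{2\pi(1+2s^2)} .
\]
Taking $Z=i/\sqrt2$ in \eqref{Iform}, we find $\I[\phi_*]=1$. Since $(1+2s^2)\phi_*$ is constant and $\I[s^2]=-\pi$,
\begin{equation}\label{mom}
\I[\phi_0]=1,\qquad\I[s\phi_0]=0,\qquad\I[s^2\phi_0]=-1 .
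\end{equation}
The function $j(k)=\I[\phi_0\sqrt{k^2+s^2}]$ is continuous for $k\ge0$, and $j(k)/k\to1$ as $k\to\infty$. We have $\I[|s|]=-2$ and
\[
\phi_0=\frac{1+\sqrt3}{2\pi}+\frac{\sqrt3\,(1-s^2)}{\pi(1+2s^2)} .
\]
Using \eqref{Ipos}, the substitution $y=\sqrt{1-s^2}$ and the convexity of the resulting integrand, we get
\[
\pi j(0)=-1-\sqrt3+2\sqrt3\int_0^1\frac{dy}{3-2y^2}\le-1-\sqrt3+\frac{4\sqrt3}3<0 .
\]
Fix $k>0$ with $j(k)=0$. Since $\phi_0$ is even, it is admissible.

\textit{Step 2. Stability.} For $\phi_0$ we have $Q'=\operatorname{diag}(1,-1)$. For $|t|<1$, $\dot H(t)$ is the limit of $\Re\I[\phi_0\,\xi\otimes\xi/(Z-s)]$ as $Z\to t$ from the upper half-plane. In this limit $\Re\I[1/(Z-s)]\to0$. The identity
\[
\frac{\phi_*(s)}{Z-s}=\frac{\phi_*(Z)}{Z-s}+\frac{2(Z+s)}{1+2Z^2}\,\phi_*(s)
\]
therefore gives $\dot H_{11}=2t/(1+2t^2)$. By \eqref{mom}, $\dot H_{12}=1-t\dot H_{11}$ and $\dot H_{22}=t^2\dot H_{11}-t$. Hence
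\[
\dot H(t)=\frac1{1+2t^2}\begin{pmatrix}2t&1\\1&-t\end{pmatrix},\qquad
A_\tau=\begin{pmatrix}1&-\tau/2\\-\tau/2&1\end{pmatrix},\qquad
A_\tau:\dot H(t)=\frac{t-\tau}{1+2t^2}.
\]
So the pair is stable. The form $\Theta_1=8x_1x_2-3|x'|^2$ satisfies $\Theta_1(1,1)=2$ and $A_\tau:D^2\Theta_1=-12-8\tau\le-4$.

\textit{Step 3. Moving the null directions.} The functions $1,s,s^2,\gamma,s\gamma$ are linearly independent. By \eqref{Ipos}, adding to $\phi_0$ an element of a suitable five dimensional subspace of $C_c^\infty(-1,1)$ changes the moments \eqref{mom} at will and preserves \eqref{adm}. A small addition $\varphi$ changes $H$ by the logarithmic potential of $\varphi\,\xi\otimes\xi\,(1-s^2)^{-3/2}$, which is small in $C^2[-1,1]$. Thus every pair $(t_-,t_+)$ close to $(-1,1)$ arises from an admissible $\phi$ for which (1) holds and $A_\tau:D^2\Theta_1\le-3$.

Fix such a $t_-<-1$. For a large constant $a$,
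\[
\Theta_1(t,1)-\tfrac a2(t-t_-)(t-1)>0\qquad\text{on }[-1,1].
\]
This remains true when the factor $t-1$ is replaced by $t-t_+$, with $t_+<1$ close to $1$. Since $A_\tau:Q'=0$, the form $\Theta_0=\Theta_1-aQ'[x']$ satisfies (3).
\end{proof}

From now on $k$, $\phi$, $w$ and $Q$ are fixed. Note that $Q$ has signature $(+,+,-)$.

Choose a smooth, positive, even function $\Theta$ on $\R^3\setminus\{0\}$, homogeneous of degree two, which equals $\Theta_0-a'x_3^2$ near $\Sigma\cap\Sp$. We take $a'$ so large that $L:D^2\Theta\le-3$ there. Then choose a smooth even function $V\ge0$ on $\Sp$, vanishing near $\Sigma$, such that $A:D^2\Theta-V\Theta\le-3$ on $\Sp$ for $A=L$ and for all $A=A_\tau$. Let $\mathcal K\subset\Sp\setminus\Sigma$ be a compact neighborhood of $\supp V$.

The fixed point argument will take place in the set
\[
\mathcal B=\{f\in C^{2,1/2}(\Sp):\ f\text{ is even},\ \supp f\subset\supp V,\ \|f\|_{C^{2,1/2}}\le b\}.
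\]
It is convex and compact in $C(\Sp)$, and on it uniform convergence implies convergence in $C^{2,1/4}$. For $f\in\mathcal B$ put
\[
w_f=w+z_f,\qquad Q_f=Q+Y_f,\qquad H_f(t)=H(t)+D'^2z_f(t,1,0).
\]
If $b$ is small, then $(H_f,Q_f')$ is stable. From here on $A_\tau$ and $c_\tau$ refer to this pair, and $\mathcal A_f=\{L\}\cup\{A_\tau:|\tau|\le1\}$.

\begin{lemma}\label{le:f}
There are $c_*,C>0$ such that, if $b$ is small and $f\in\mathcal B$, then
\begin{align}
&A:Q_f=0,\qquad A:D^2\Theta-V\Theta\le-2&&\text{on }\Sp,\text{ for }A\in\mathcal A_f,\label{theta}\\
&L:D^2w_f=f,\quad A_\tau:D^2w_f-c_\tau\ge f,\quad D'^2w_f\ge-CI&&\text{on }\Sp\setminus\Sigma,\label{ineq}\\
&A_\tau:D^2w_f-c_\tau\ge f+c_*&&\text{on }\mathcal K.\label{gap}
\end{align}
\end{lemma}

\begin{proof}
Only the inequalities for $q=A_\tau:D^2w_f-c_\tau$ need an argument. This function is homogeneous of degree zero and solves $L:D^2q=0$ away from $\Sigma$ and the cone over $\supp f$. By Lemma \ref{le:w}(3) and stability, $\liminf q\ge0$ at every point of $\Sigma\cap\Sp$.

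For $f=0$, the function $q$ is unbounded, so the strong maximum principle gives $q>0$ on $\Sp\setminus\Sigma$. Hence $q\ge3c_*$ on $\mathcal K$ for some $c_*>0$ and all $\tau$. For small $b$ we then have $q\ge2c_*$ on $\mathcal K$ and $|f|\le c_*$. The maximum principle gives $q\ge0=f$ on the rest of $\Sp\setminus\Sigma$.
\end{proof}

\section{Construction of the operator}

We first realize $Q_f$ as the velocity of a rotating quadratic form.

\begin{lemma}\label{le:rot}
If $b$ is small, there are $c_0>0$ and the following objects, which depend continuously on $f\in\mathcal B$: a vector $e\in\Sigma^\circ$, a matrix $P_0\ge0$ with kernel $\R e$, a matrix $E>0$, and a group $R_\alpha=\exp(\alpha J)$ of minimal period $2\pi$. They satisfy
\begin{equation}\label{rot1}
R_\alpha^TER_\alpha=E,\qquad J^TP_0+P_0J=Q_f,
\end{equation}
and, for every symmetric $A$ with $A:Q_f=0$ and $\dist(A,\mathcal A_f)\le c_0$,
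\begin{equation}\label{rot2}
A:(R_\alpha^TP_0R_\alpha-P_0)\ge c_0\alpha^2\qquad\text{for }|\alpha|\le\pi .
\end{equation}
\end{lemma}

\begin{proof}
An invertible matrix $U$ acts on these objects by
\[
(e,P_0,E,J)\mapsto(U^{-1}e,\ U^TP_0U,\ U^TEU,\ U^{-1}JU),
\]
and it transforms $J^TP_0+P_0J$ by congruence. If \eqref{rot1} holds and $A:Q_f=0$, the left side of \eqref{rot2} vanishes together with its derivative at $\alpha=0$. For such $A$, an inequality of the form \eqref{rot2} therefore survives small perturbations of the data.

\textit{Step 1.} Start from $e=(0,0,1)$, $P_0=\operatorname{diag}(1,2,0)$, $E=I$ and $Jx=\pm3^{-1/2}(1,1,1)\times x$. The matrix $P_0J-JP_0$ has zero diagonal, and all its other entries are nonzero. So it is nonsingular and traceless, and for one choice of the sign its signature is $(+,+,-)$. It has $e$ as a null vector. Since $Je\notin\R e$ and $R_\alpha e\notin\R e$ for $0<|\alpha|\le\pi$, we have $P_0[R_\alpha e]\ge c\alpha^2$.

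The isometries of a form of this signature act transitively on its nonzero null vectors. After acting by a suitable $U$, we may thus assume that $e=(t_+,1,0)$, that \eqref{rot1} holds for $f=0$, and that \eqref{rot2} holds for $A=e\otimes e$.

\textit{Step 2.} Choose a null vector $\tilde e$ of $Q$ with $e^TQ\tilde e=1$. Let $U_\lambda$ multiply $e$ by $\lambda$, multiply $\tilde e$ by $\lambda^{-1}$, and fix their $Q$-orthogonal complement. Then $U_\lambda^TQU_\lambda=Q$, and
\[
\lambda^{-2}U_\lambda AU_\lambda^T\to\big(\tilde e^TQAQ\tilde e\big)\,e\otimes e\qquad\text{as }\lambda\to\infty,
\]
uniformly for $A\in\mathcal A_0$. The coefficient has a positive lower bound, because $A\ge c\,e\otimes e$ on $\mathcal A_0$. Since $A:U^TXU=UAU^T:X$, acting by $U_\lambda$ with $\lambda$ large gives \eqref{rot2} for all $A\in\mathcal A_0$.

\textit{Step 3.} The leading principal minors of $Q$ are nonzero. The Gram--Schmidt process gives upper triangular matrices $U_f$, continuous in $f$ and close to $I$, with $U_f^TQU_f=Q_f$. They preserve the plane $\{x_3=0\}$. Acting by $U_f$, and decreasing $b$ and $c_0$, we obtain the lemma.
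\end{proof}

We now fix $b$. Six small parameters remain, and they will be chosen in the order
\begin{equation}\label{order}
\eta,\quad\vartheta,\quad\sigma,\quad\varepsilon,\quad\varrho,\quad\delta .
\end{equation}
Each is small in terms of the preceding ones, and none depends on $f$. Unless indicated otherwise, constants $C$ are independent of these parameters and of $f$.

Consider the flat double cone
\[
\mathcal C=\{\ell>0\},\qquad \ell(x)=\big(\vartheta|x_2|-\vartheta|x_1|-|x_3|\big)_+ .
\]
It contains $\Sigma^\circ$, and $\overline{\mathcal C}\cap\mathcal K=\emptyset$ for small $\vartheta$. Its faces have the four normals $\nu=(\pm\vartheta,\vartheta,\pm1)$. We have $\ell\le\min_\nu|\nu\cdot x|$, with equality on $\overline{\mathcal C}$.

We tilt $A_\tau$ to make it tangent to these faces. Let $\Pi_\nu x'=(x',-\nu'\cdot x'/\nu_3)$, and put $A_{\tau,\nu}=\Pi_\nu(A_\tau+aQ_f')\Pi_\nu^T$, where the number $a=O(\vartheta)$ is determined by $A_{\tau,\nu}:Q_f=0$. Then
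\begin{equation}\label{tilt}
A_{\tau,\nu}\ge0,\qquad\ker A_{\tau,\nu}=\R\nu,\qquad|A_{\tau,\nu}-A_\tau|\le C\vartheta .
\end{equation}
In particular, by \eqref{theta},
\begin{equation}\label{theta2}
A:D^2\Theta-V\Theta\le-1\quad\text{on }\Sp,\qquad\text{for }A=L\text{ and }A=A_{\tau,\nu}.
\end{equation}
Set $P=P_0-\varepsilon E$ and
\begin{align*}
\mathcal G(N)&=\min\Big\{L:N,\ \min_{\tau,\nu}\,(A_{\tau,\nu}:N-c_\tau)\Big\},\\
G^0(M)&=\min_{\alpha}\ \min_{(A,c)}\big\{A:(R_\alpha^TMR_\alpha-P)-\delta c\big\},
\end{align*}
where $(A,c)$ runs over $(L,0)$ and the pairs $(A_{\tau,\nu}+\delta^2L,\,c_\tau)$. Let $G$ be the convolution of $G^0$ with a standard mollifier of radius $\delta^2$, radial for the norm $(\tr(E^{-1}M)^2)^{1/2}$.

The function $G$ is concave and uniformly elliptic, with constants depending on $\delta$. It satisfies (H3) and $G(R_\alpha^TMR_\alpha)=G(M)$, and it depends continuously on $f$.

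\begin{lemma}\label{le:G}
(1) For all $N\in\mathcal S_{3\times3}$,
\[
-C\delta(1+|N|^2)\le\delta^{-1}G(P+\delta N)-\mathcal G(N)\le C\delta(1+\delta|N|).
\]

(2) On bounded subsets of $\{N:\min_{\tau,\nu}(A_{\tau,\nu}:N-c_\tau)>L:N+c_*/2\}$, the function $\delta^{-1}G(P+\delta N)-L:N$ and each of its derivatives are $O(\delta)$.
\end{lemma}

\begin{proof}
We have $|G-G^0|\le C\delta^2$. The upper bound follows by taking $\alpha=0$. Since $E$ is invariant, \eqref{rot2} also holds with $P$ in place of $P_0$. Therefore
\[
A:\big(R_\alpha^T(P+\delta N)R_\alpha-P\big)\ge c_0\alpha^2+\delta A:N-C\delta|\alpha||N|\ge\delta A:N-C\delta^2|N|^2,
\]
which gives the lower bound.

In (2), these estimates show that only the pair $(L,0)$ contributes to $G^0$ within distance $C\delta^2$ of $P+\delta N$. By \eqref{rot2} and the implicit function theorem, $\min_\alpha L:(R_\alpha^T(P+X)R_\alpha-P)$ is a smooth function of $X$ in a fixed neighborhood of $0$. It equals $L:X+O(|X|^2)$, and (2) follows.
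\end{proof}

For small $\delta$, every $x\ne0$ can be written uniquely as $x=rR_{-\delta\log r}\,\omega$ with $r>0$ and $\omega\in\Sp$. On compact subsets of $\R^3\setminus\{0\}$ we have $r=|x|+O(\delta)$ and $\omega=x/|x|+O(\delta)$ in every $C^m$ norm. For a function $v$ defined on $\Sp$, put
\[
v^{[d]}(x)=r^dv(\omega),\qquad\widehat v=(P[\,\cdot\,]+\delta v)^{[2]} .
\]
We call functions of the form $v^{[2]}$ \emph{spiral}. These are the functions satisfying \eqref{spiral} for the present group $R_\alpha$. By \eqref{rot1},
\begin{equation}\label{Pexp}
(P[\,\cdot\,])^{[2]}(x)=P[R_{\delta\log r}\,x]=P[x]+\delta Q_f[x]\log|x|+O(\delta^2)
\end{equation}
in the same norms. Hence, if $v$ has drift $Q_f$ and is $C^2$ near a point of $\Sp$, then at that point
\begin{equation}\label{hat}
|D^2\widehat v-P-\delta D^2v|\le C\delta^2\big(1+|v|+|Dv|+|D^2v|\big).
\end{equation}

\section{Barriers}

We first construct barriers for $\mathcal G$. The upper one comes from a slightly wider sector, and the lower one from a slightly narrower sector.

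\begin{lemma}\label{le:lin}
Let $\eta$ be small, $\vartheta\le\vartheta(\eta)$ and $\varrho>0$. There are continuous even functions $\overline v$ and $\underline v$ with drift $Q_f$, satisfying $|\overline v-w_f|\le C\eta$ and $\underline v\ge w_f-C\eta$ on $\Sp$, with the following properties.

(1) $\overline v$ is smooth and independent of $\varrho$, and
\begin{align*}
L:D^2\overline v&\le f+V(\overline v-w_f)-\eta&&\text{on }\Sp,\\
A_{\tau,\nu}:D^2\overline v(x)&\le c_\tau-\eta&&\text{for }x\in\overline{\mathcal C}\cap\Sp,\ \tau=x_1/x_2,\text{ and all }\nu .
\end{align*}

(2) At each $x\in\Sp$ with $\dist(x,\R e)\ge\varrho$, the function $\underline v$ is touched from below by a function $v$ with drift $Q_f$, of class $C^2$ near $x$, such that
\begin{equation}\label{sub}
\mathcal G(D^2v)\ge f+V(v-w_f)+\eta\qquad\text{at }x .
\end{equation}
The supremum of $\underline v$ on $\Sp$, and the derivatives up to order two of $\overline v$ and $v$ at the points in question, are bounded in terms of $\eta,\vartheta,\varrho$.
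\end{lemma}

\begin{proof}
\textit{Step 1. Changing the sector.} Let $T_\pm=\operatorname{diag}(1\mp\eta,1,1)$, $\Sigma_\pm=T_\pm^{-1}\Sigma$, and
\[
w^\pm(x)=w_f(T_\pm x)+\big(Q_f[x]-Q_f[T_\pm x]\big)\log|x| .
\]
These functions have drift $Q_f$. We work in a fixed shell around $\Sp$ and extend $f$ homogeneously of degree zero. Since $w_f$ is Lipschitz there, $|w^\pm-w_f|\le C\eta$. Outside $\Sigma_\pm$,
\[
L:D^2w^\pm=f+k^2\big((1\mp\eta)^2-1\big)(\partial_{11}w_f)(T_\pm x)+O(\eta).
\]
Also $T_-A_\tau T_-=(1-C\eta)A_\tau+A'$, where $A'$ is a nonnegative $2\times2$ matrix of size $O(\eta)$. Therefore \eqref{ineq} gives
\begin{align}
&L:D^2w^+\le f+C\eta&&\text{outside }\Sigma_+,\label{wp}\\
&L:D^2w^-\ge f-C\eta,\qquad A_\tau:D^2w^--c_\tau\ge f-C\eta&&\text{outside }\Sigma_-.\label{wm}
\end{align}

\textit{Step 2. The upper barrier.} By Lemma \ref{le:w}(2), $w^+$ is $C^1$ on each side of $\{x_3=0\}$, and the jump of $\partial_3w^+$ is nonpositive. So \eqref{wp} holds in the whole shell in the sense of distributions.

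Let $x^0\in\Sigma\cap\Sp$ and $\tau=x^0_1/x^0_2$. This point lies in the relative interior of $\Sigma_+$. In a ball around it, whose radius depends only on $\eta$, the distribution $D^2w^+$ is the sum of a matrix field $X$ with $|X|\le C(\eta)$ and a nonpositive measure times $e_3\otimes e_3$. The block $X'$ is continuous. Since $H_f$ is Lipschitz and $A_\tau:Q_f=0$, we have $A_\tau:X(x^0)=c_\tau+O(\eta)$. In a smaller ball we conclude that, as distributions,
\begin{equation}\label{wp2}
A:D^2w^+\le c_\tau+C\eta+C(\eta)|A-A_\tau|\qquad\text{for every }A\ge0 .
\end{equation}

Average $w^+(Ox)$ over the compact group $\{O:OLO^T=L\}$, using a smooth probability density supported within distance $\iota$ of $I$. The group is transitive on an ellipsoid, so the average is smooth away from $0$. Its drift is $Q_f-Y$ with $Y=O(\iota)$. Add $Y[x]\log|x|$, and call the result $\tilde w$.

Take $\iota$ and $\vartheta$ small in terms of $\eta$. Then $|\tilde w-w_f|\le C\eta$ and $L:D^2\tilde w\le f+C\eta$ on $\Sp$. Each $x\in\overline{\mathcal C}\cap\Sp$ is within $C\vartheta$ of a point $x^0\in\Sigma\cap\Sp$ with the same $\tau$. Applying \eqref{wp2} to $A=OA_{\tau,\nu}O^T$, we get $A_{\tau,\nu}:D^2\tilde w(x)\le c_\tau+C\eta$. By \eqref{theta2}, and because $V=0$ on $\overline{\mathcal C}\cap\Sp$, the function $\overline v=\tilde w+C_1\eta\Theta$ satisfies (1) if $C_1$ is large.

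\textit{Step 3. The lower barrier away from $\Sigma_-$.} In the coordinates $y=(x_1/x_2,\ x_3/(\vartheta x_2))$, the cone $\mathcal C$ becomes the square $\{|y_1|+|y_2|<1\}$. The sector $\Sigma_-$ becomes a compact segment inside it, which does not depend on $\vartheta$. Define
\[
\psi=\sum_{\pm,\pm}\log(1\pm y_1\pm y_2)+a_1y_1+a_0\quad\text{in }\mathcal C,\qquad\psi=-\infty\quad\text{outside }\mathcal C .
\]
This function is strictly concave in $y$ and even in $y_2$. Choose $a_1$ so that its only critical point corresponds to the line $\R e$. Then choose $a_0=a_0(\eta)$ so that $\psi\ge3$ on $\Sigma_-\cap\Sp$. The set $\{\psi\le2\}\cap\Sp$ has distance at least $c(\eta)\vartheta$ from $\Sigma_-$.

The components of $\nabla'w_f$ are uniformly continuous in the shell. Near $\Sigma$, and outside it, they are annihilated by $L:D^2$. Interior gradient estimates, together with the equation for $\partial_{33}w_f$, give $|D^2w_f|=o(1/d)$ as $d=\dist(x,\Sigma)\to0$, uniformly in $f$. Hence $\vartheta|D^2w^-|\le\eta$ on $\{\psi\le2\}\cap\Sp$ for small $\vartheta$. By \eqref{wm}, \eqref{tilt} and \eqref{theta2}, the function
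\[
v_1=w^--C_1\eta\Theta
\]
satisfies \eqref{sub} on this set, if $C_1$ is large.

\textit{Step 4. The lower barrier near $\Sigma_-$.} Put $C_2=\sup_{\Sp}|v_1|+2$ and
\[
v_2=Q_f[x]\log|x|+|x|^2\big(\exp(m\psi)-C_2\big),\qquad\underline v=\max(v_1,v_2).
\]
We have $v_2<v_1$ on $\{\psi\le0\}$. For large $m$, we have $v_2>v_1$ on $\{\psi\ge1\}$. It remains to check \eqref{sub} for $v_2$ on the compact set
\[
\{x\in\Sp:\ \psi\ge0,\ \dist(x,\R e)\ge\varrho\}\subset\mathcal C .
\]
On this set $\nabla\psi\ne0$ and $x\cdot\nabla\psi=0$, whereas $x\cdot\nu\ne0$. So $\nabla\psi$ is never parallel to $\nu$. By \eqref{tilt}, $\nabla\psi^TA\nabla\psi\ge c'>0$ for $A=L$ and for all $A=A_{\tau,\nu}$. Consequently
\[
A:D^2v_2\ge\exp(m\psi)(c'm^2-C'm)-C',
\]
where $c'$ and $C'$ depend only on $\eta,\vartheta,\varrho$. Since $f=V=0$ on this set, \eqref{sub} holds for large $m$.
\end{proof}

For $f\in\mathcal B$, consider the auxiliary problem
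\begin{equation}\label{aux}
\max\big\{G(D^2u)-h(x,u),\,-u\big\}=0\quad\text{in }\R^3\setminus\{0\},
\end{equation}
where
\[
h(x,u)=\delta f^{[0]}(x)+V^{[-2]}(x)\big(u-\widehat{w_f}(x)\big).
\]
A subsolution satisfies $G\ge h$ wherever it is positive. A supersolution is nonnegative and satisfies $G\le h$. The problem is invariant under $x\mapsto-x$ and under $u\mapsto r^{-2}u(rR_{-\delta\log r}\,\cdot)$. Thus, for spiral functions, the inequalities only need to be checked on $\Sp$. There we have
\begin{equation}\label{hS}
h(x,\widehat v)=\delta\big(f+V(v-w_f)\big).
\end{equation}

\begin{lemma}\label{le:aux}
If the parameters \eqref{order} are successively small, then \eqref{aux} has an even spiral solution $u_f$ for each $f\in\mathcal B$, with
\begin{equation}\label{trap}
-C\eta\delta\le u_f-\widehat{w_f}\le C\eta\delta+\sigma\ell^2\qquad\text{on }\Sp .
\end{equation}
The map $f\mapsto u_f|_{\Sp}$ is continuous from $\mathcal B$ to $C(\Sp)$.
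\end{lemma}

\begin{proof}
\textit{Step 1. A subsolution and a supersolution.} Let
\[
\underline u=\widehat{\underline v},\qquad\overline u=\widehat{\overline v}+\sigma(\ell^2)^{[2]} .
\]
Since $\ell(e)>0$, we have $P_0[x]+\sigma\ell^2>0$ on $\Sp$. Choose $\varepsilon$ so that $P[x]+\sigma\ell^2>0$ on $\Sp$ and $P[x]>0$ on $\mathcal K$. Since $P[e]<0$, we can then choose $\varrho$ so that $P[x]<0$ whenever $x\in\Sp$ and $\dist(x,\R e)\le\varrho$. These choices are uniform in $f$, because $\mathcal B$ is compact.

For small $\delta$, the function $\underline u$ is negative at the points of $\Sp$ within $\varrho$ of $\R e$. At the other points we combine \eqref{sub}, \eqref{hat}, \eqref{hS} and Lemma \ref{le:G}(1). This shows that $\underline u$ is a subsolution.

Likewise $\overline u>0$, and $G(D^2\overline u)<h(x,\overline u)$ on $\Sp\setminus\overline{\mathcal C}$ by Lemma \ref{le:lin}(1). At a point of $\overline{\mathcal C}\cap\Sp$, choose $\nu$ with $\ell=|\nu\cdot x|$. The smooth function $\widehat{\overline v}+\sigma((\nu\cdot x)^2)^{[2]}$ touches $\overline u$ from above there. Its Hessian is $P+\delta N$, where
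\[
N=D^2\overline v+2\sigma\delta^{-1}\nu\otimes\nu+O(\sigma)+o(1)\qquad\text{as }\delta\to0 .
\]
Because $A_{\tau,\nu}\nu=0$, Lemma \ref{le:lin}(1) gives $\mathcal G(N)\le-\eta+C\sigma+o(1)$. Take $\sigma\le\eta/(2C)$. Since $\delta|N|$ is bounded, Lemma \ref{le:G}(1) yields $G(P+\delta N)<0=h$. Hence $\overline u$ is a supersolution.

\textit{Step 2. Comparison.} Let $u^0=(P[\,\cdot\,]-\sqrt\delta\,\Theta)^{[2]}$. On $\Sp$ we have $D^2u^0=P-\sqrt\delta D^2\Theta+O(\delta)$ and $h(x,u^0)=-\sqrt\delta\,V\Theta+O(\delta)$. By Lemma \ref{le:G}(1) and \eqref{theta2},
\[
G(D^2u^0)-h(x,u^0)\ge\sqrt\delta-C\delta\ge\sqrt\delta/2 .
\]
Moreover, $\underline u$ and $\overline u$ are at least $P[x]-C\delta>u^0$ on $\Sp$.

Let $z$ be an upper semicontinuous spiral subsolution, and let $v>u^0$ be a lower semicontinuous spiral supersolution. We claim that $z\le v$. Otherwise, by compactness of $\Sp$, there is $\theta\in(0,1)$ for which $z_\theta=(1-\theta)z+\theta u^0$ touches $v$ from below at some $x^0\in\Sp$. There $z>v\ge0$. Since $G$ is concave and $h$ is affine in $u$, we have
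\[
G(D^2z_\theta)\ge h(x,z_\theta)+\theta\sqrt\delta/2
\]
in the viscosity sense wherever $z>0$. We double the variables and apply the theorem on sums \cite[Theorem 3.2]{CIL}. This gives points $x^j,y^j\to x^0$, with $z(x^j)\to z(x^0)$ and $v(y^j)\to v(x^0)$, and matrices $X_j\le Y_j+o(1)I$ such that
\[
G(X_j)\ge h(x^j,z_\theta(x^j))+\theta\sqrt\delta/2,\qquad G(Y_j)\le h(y^j,v(y^j)).
\]
As $G$ is monotone and Lipschitz and $h$ is continuous, this is impossible.

\textit{Step 3. Existence and continuity.} Step 2 gives $\underline u\le\overline u$. Let $u_f$ be the supremum of all subsolutions of \eqref{aux} between these functions. This family is invariant under the symmetries of \eqref{aux}, so $u_f$ is even and spiral. By Perron's method \cite[Section 4]{CIL}, its upper envelope is a subsolution and its lower envelope is a supersolution. They agree by Step 2. Thus $u_f$ is a continuous solution, and \eqref{trap} follows from Lemma \ref{le:lin}.

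If $f_j\to f$, the corresponding $G$, $h$ and $R_\alpha$ converge locally uniformly. The upper and lower half-relaxed limits of $u_{f_j}$ are then a spiral subsolution and a spiral supersolution for $f$, and both satisfy \eqref{trap}. By Step 2, both equal $u_f$.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}

\begin{proof}[Proof of Theorem \ref{thm:1}]
\textit{Step 1. Removing the auxiliary terms.} For $f\in\mathcal B$, let
\[
v=\delta^{-1}(u_f-\widehat{w_f}),\qquad\mathcal T(f)=-Vv|_{\Sp}.
\]
The map $\mathcal T:\mathcal B\to C(\Sp)$ is continuous. We show that $\mathcal T(\mathcal B)\subset\mathcal B$.

Cover $\supp V$ by finitely many fixed balls $B_{r_0/4}(x^i)$ such that each $B=B_{r_0}(x^i)$ is compactly contained in the interior of the cone over $\mathcal K$. By \eqref{trap}, we have $|v|\le C\eta$ and $u_f>0$ in $B$. Hence $\Phi(D^2v,v,x)=0$ in $B$, where
\[
\Phi(N,z,x)=\delta^{-1}G\big(P+\delta(N_\delta(x)+N)\big)-f^{[0]}-V^{[-2]}z,\qquad N_\delta=\delta^{-1}(D^2\widehat{w_f}-P).
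\]
By \eqref{Pexp} and Lemma \ref{le:z}, $N_\delta$ and $f^{[0]}$ are bounded in $C^{2,1/2}(\overline B)$. As $\delta\to0$, they converge uniformly to $D^2w_f$ and $L:D^2w_f$, respectively. By \eqref{gap} and \eqref{tilt}, there is $\rho>0$, independent of the parameters and of $f$, such that Lemma \ref{le:G}(2) applies to $N_\delta+N$ for $|N|\le2\rho$. In this range,
\[
\Phi(N,z,x)-\big(L:N-V^{[-2]}z\big)\to0\qquad\text{as }\delta\to0
\]
in $C^{2,1/4}$, together with its derivatives in $N$, uniformly in $f$.

Since $V\ge0$, the implicit function theorem gives a solution $v_0$ of $\Phi(D^2v_0,v_0,x)=0$ in $B$ with zero boundary values, and $v_0\to0$ in $C^{4,1/4}(\overline B)$. For small $\eta$ and $\delta$, Proposition \ref{pro:2} applies to the equation for $v-v_0$, with constants independent of the parameters and of $f$. So $v$ is bounded in $C^{2,\beta}(B_{r_0/2}(x^i))$, with $|D^2v|\le2\rho$. The Schauder estimates bound $v$ in $C^3(B_{r_0/3}(x^i))$. By interpolation,
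\[
\|\mathcal T(f)\|_{C^{2,1/2}(\Sp)}\le C\eta^{1/6}\le b
\]
if $\eta$ is small.

By Schauder's fixed point theorem, $\mathcal T(f)=f$ for some $f\in\mathcal B$. For this $f$ and $u=u_f$, we have $h(x,u(x))\equiv0$.

\textit{Step 2. A global solution.} For $A\in\mathcal A_f$ we have $A:P_0\ge c>0$, since $A\ge0$ has rank at least two and $\ker P_0$ is a line. Thus $G(0)\le-L:P+C\delta^2<0$. The operator
\[
F=1+G/|G(0)|
\]
satisfies (H1)--(H3), and $u$ solves \eqref{OP} in $\R^3\setminus\{0\}$. Put $u(0)=0$. By Proposition \ref{pro:1}(1) and \eqref{spiral}, the quantities $|x|^{-2}u$, $|x|^{-1}|Du|$ and $|D^2u|$ are bounded. Hence $u\in W^{2,\infty}_{loc}(\R^3)$, and by Proposition \ref{pro:1}(2) it solves \eqref{OP} in $\R^3$.

We now make a linear change of variables that turns $E$ into $I$, and $R_\alpha$ into the rotation about the prescribed axis. It preserves (H1)--(H3), and its distortion is bounded on $\mathcal B$. By \eqref{trap} and \eqref{spiral}, in the new variables
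\begin{equation}\label{close}
|u(x)-P_0[x]|\le C\eta\qquad\text{for }|x|=1 .
\end{equation}

\textit{Step 3. Proof of (i) and (ii).} By \eqref{spiral}, the limits of $u_r$ along sequences $r\to0$ or $r\to\infty$ are exactly the functions $u\circ R_\alpha$. Since $u\not\equiv0$, we also get $0\in\Gamma(u)$.

Suppose that $u\circ R_\alpha=u$ with $|\alpha|\le\pi$. Then \eqref{close} and \eqref{rot2} give $\alpha^2\le C\eta$. The angles with this property form a subgroup of $\R/2\pi\mathbb Z$, which must therefore be trivial for small $\eta$. So the functions $u\circ R_\alpha$ are pairwise distinct, and none of them is homogeneous.

If $|\Omega^c(u)|=0$, then $u$ is a quadratic polynomial by Proposition \ref{pro:1}(3). As $u(0)=|Du(0)|=0$, it is homogeneous, a contradiction. Thus $|\Omega^c(u)|>0$, and the interior of $\Omega^c(u)$ is nonempty by Proposition \ref{pro:1}(1). By \eqref{spiral}, the density of $\Omega^c(u)$ in $B_r$ does not depend on $r$. By \eqref{close}, the set $\Omega^c(u)\cap\partial B_r$ lies within an angle $C\sqrt\eta$ of $\pm R_{-\delta\log r}\,e$. So this density is at most $C\eta$.

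Since $P_0Je=Q_fe\ne0$, the line $\R e$ is not invariant under $R_\alpha$. By compactness, $\max_\alpha P_0[R_\alpha\omega]\ge c>0$ for all unit vectors $\omega$, with $c$ independent of $f$. If $u(r\omega)=0$ for all small $r$, then $u(R_\alpha\omega)=0$ for every $\alpha$, which contradicts \eqref{close}. Hence $\Omega^c(u)$ contains no segment issuing from $0$. It contains $0$ and other points, so it is not convex. Therefore none of the functions $u\circ R_\alpha$ is convex.

\textit{Step 4. Proof of (iii).} The function $G^0$ is a minimum of affine functions $M\mapsto A':M-b'$. Their constants $b'=A:P+\delta c$ lie in a fixed compact subinterval of $(0,\infty)$, by Step 2. Thus $DG^0(X):X-G^0(X)$ lies in this interval for almost every $X$. After mollification, $b(X)=DG(X):X-G(X)$ still lies between two positive constants. By concavity,
\[
G(M)=\inf_X\,b(X)\Big(\frac{DG(X)}{b(X)}:M-1\Big).
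\]
Let $\mathcal M$ be the closure of $\{DG(X)/b(X)\}$. It is a compact set of positive definite matrices, and $\min_{A\in\mathcal M}A:M-1$ has the same sign as $G(M)$. So this Bellman operator and $F$ have the same solutions of \eqref{OP}.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}

Let $F$ and $u$ be given by Theorem \ref{thm:1}. Define
\[
F_n(M)=F\big((M_{ij})_{i,j\le3}\big)+\sum_{i>3}M_{ii},\qquad U(x)=u(x_1,x_2,x_3).
\]
Then $F_n$ satisfies (H1)--(H3), and $U$ solves \eqref{OP} for $F_n$ by Proposition \ref{pro:1}(2). It satisfies \eqref{spiral}, with $R_\alpha$ acting on the first three variables.

Statements (a), (b) and (c) fail for $U$ by Theorem \ref{thm:1}(i). The set $\Omega^c(U)$ has constant positive density in the balls $B_r$, and every segment issuing from $0$ that it contains lies in $\{0\}\times\R^{n-3}$. A Lipschitz subgraph contains an open cone of such segments, so (d) fails. Finally, $W(U_r)$ is periodic in $\log r$ for every functional $W$. If it is monotone, then it is constant, although $U$ is not homogeneous. So (e) fails. \qed

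\end{document}
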